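\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[The Hasse principle on group compactifications]{The Hasse principle for random hypersurfaces on compactifications of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G12, 11G35, 14M27}
\keywords{Hasse principle, Fano hypersurface, group compactification, Hecke point}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Ncal{\mathcal{N}}
\def\Ocal{\mathcal{O}}
\def\bp{\mathbf{p}}
\def\lmax{\mathfrak{l}}
\DeclareMathOperator{\End}{End}
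\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
Poonen and Voloch conjectured that almost all Fano hypersurfaces in a projective space over $\QQ$ satisfy the Hasse principle. This is now known, and a conjecture of Colliot-Th\'el\`ene predicts the same in other rational ambient varieties. We prove it for every smooth projective equivariant compactification $X$ of a split reductive group that is not a torus. More generally, if $L$ is ample and $-K_X-L$ is big, then the members of $|L|$ with a rational point have positive density, equal to the product of the local densities. In particular, the result applies to the wonderful compactifications of all split adjoint groups.
\end{abstract}

\maketitle

\section{Introduction}

Our base field is $\QQ$. A variety satisfies the \emph{Hasse principle} if it has a rational point as soon as it has a point over every completion $\QQ_v$. For rationally connected varieties, and so for Fano varieties, the expected picture is the following:

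\begin{conj}[Colliot-Th\'el\`ene \cite{CT}] \label{conj:CT}
For smooth projective geometrically rationally connected varieties, the Brauer--Manin obstruction is the only obstruction to the Hasse principle.
\end{conj}

Let $X$ be a smooth projective $\QQ$-rational variety, and $S \subset X$ a smooth ample divisor that is Fano of dimension at least $3$. By the Lefschetz theorems, all Brauer classes on $S$ are constant, so Conjecture \ref{conj:CT} predicts the Hasse principle for $S$. This is open even for quartic threefolds, and one therefore asks for the Hasse principle for almost all members of a linear system $|L|$.

To make this precise, fix any basis of $V := H^0(X,L)$. It defines a lattice $V_\ZZ$ and a Euclidean norm. The \emph{density} of a subset of $V_\ZZ$ is the limit of its proportion in the ball of radius $N \to \infty$. Write $S_F \subset X$ for the zero scheme of $F \in V$. Let $c_p$ be the measure of the set of $F \in V_{\ZZ_p}$ with $S_F(\QQ_p) \ne \emptyset$, and $c_\infty$ the proportion of $F$ in the unit ball of $V_\RR$ with $S_F(\RR) \neq \emptyset$.

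For Fano hypersurfaces in $X = \PP^n$, $n \ge 3$, Poonen and Voloch \cite{PV} conjectured that those with a rational point have density $\prod_v c_v$. Browning, Le Boudec and Sawin \cite{BLS} proved this except for cubic surfaces, and Browning and Zanoli \cite{BZ} recently settled that case. There are results of the same kind for diagonal hypersurfaces \cite{BD} and for conic bundle surfaces \cite{FS}. For hypersurfaces in other ambient varieties, the density of everywhere locally soluble members can be computed by the work of Bright, Browning and Loughran \cite{BBL}. Fisher, Ho and Park \cite{FHP} did so for products of projective spaces, and drew consequences for rational points assuming Conjecture \ref{conj:CT}.

We consider \emph{compactifications} of a connected reductive group $G$, that is, projective $G \times G$-varieties containing $G$ as an open dense orbit. Our main result is unconditional:

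\begin{thm} \label{thm:main}
Let $G$ be a split connected reductive group that is not a torus, and $X$ a smooth compactification of $G$. Let $L$ be an ample divisor such that $-K_X-L$ is big. Then the sets
\[
\{F \in V_\ZZ : S_F(\QQ) \ne \emptyset\} \quad\text{and}\quad \{F \in V_\ZZ : S_F(\QQ_v) \ne \emptyset \text{ for all } v\}
\]
both have density $\prod_v c_v > 0$. In particular, $100\%$ of the members of $|L|$ satisfy the Hasse principle.
\end{thm}

This covers the whole Fano range, where $-K_X-L$ is ample, with no restriction on the dimension, the index or the Picard number.

\begin{coro} \label{coro:examples}
The Hasse principle holds for $100\%$ of the members of an ample linear system $|L|$ with $-K_X-L$ big, provided that $X$ is
\begin{enumerate}
\item the wonderful compactification of a nontrivial split adjoint group, for instance a variety of complete collineations;
\item a Grassmannian $\mathrm{Gr}(n,2n)$ with $n \ge 2$, or $\PP^n$ with $n \ge 3$; or
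\item a product of such varieties with each other and with a smooth projective split toric variety.
\end{enumerate}
\end{coro}

Indeed, $\mathrm{Gr}(n,2n)$ compactifies $GL_n$, and $\PP^n = \PP(\Mat_2 \oplus \QQ^{n-3})$ compactifies $(GL_2 \times \mathbb{G}_m^{n-3})/\mathbb{G}_m$. The case of $\PP^n$ is the density statement of \cite{BLS, BZ}; we do not recover the quantitative refinements of those papers. Tori and non-split groups are not treated here.

In fact, it is enough to test $K_X+L$ on a single curve:

\begin{thm} \label{thm:curve}
Let $G$ and $X$ be as in Theorem \ref{thm:main}, and $L$ an ample divisor. Let $\theta$ be the highest root of a simple factor of $G$, and $\overline{U}_\theta \subset X$ the closure of its root subgroup. If $(K_X+L) \cdot \overline{U}_\theta < 0$, then the conclusion of Theorem \ref{thm:main} holds.
\end{thm}

The translates of $\overline{U}_\theta$ cover $X$, so a big divisor has positive degree on it. Thus Theorem \ref{thm:curve} implies Theorem \ref{thm:main}.

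As in \cite{BLS, BZ}, we compute two moments of a point count by counting $F$ in the \emph{kernel lattices}, which consist of the sections vanishing at one or two given points. We count only certain long products of Hecke points of $G$, for which we prove two statements.

The first is that the kernel lattices have short bases (Theorem \ref{thm:kernel}). This rests on a slope inequality, proved by using the invariance of a maximal destabilizing subspace, as one does for homogeneous vector bundles \cite{Ramanan}. We pass from it to heights by a recurrence argument in the style of Eskin and Margulis \cite{EM}. The second is that our points are well spaced at all adelic scales (Theorem \ref{thm:spacing}). This follows from the first statement at fine scales, and from the equidistribution of Hecke points \cite{COU} at coarse scales.

Section \ref{sec:geometry} contains the geometry of $X$ that we need. In Section \ref{sec:hecke}, we construct the points and prove the two statements. In Section \ref{sec:hasse}, we compute the moments and deduce Theorem \ref{thm:curve}.

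\subsection*{Conventions}
$\PP(E)$ is the space of lines in $E$. The height $\Ht(\Pi)$ of a subspace $\Pi \subset \QQ^n$ is the covolume of $\Pi \cap \ZZ^n$. We write $d_v(u,u') = |u \wedge u'|_v/(|u|_v|u'|_v)$, with the Euclidean norm at $\infty$ and the maximum norm elsewhere. For primitive integral vectors $u,u'$, we put
\[
\Gamma(u,u') := \prod_v d_v(u,u')^{-1} = \frac{\gcd(u \wedge u')}{d_\infty(u,u')} = \frac{|u||u'|}{\Ht(\QQ u + \QQ u')},
\]
and $\Gamma(u,\pm u) := \infty$. The lattices of integral linear forms vanishing at $u$, and at both $u$ and $u'$, have covolumes $|u|$ and $|u||u'|/\Gamma(u,u')$. Their largest successive minima are denoted by $\lmax(u)$ and $\lmax(u,u')$. The letter $C$ denotes constants, not always the same, that depend only on $(G,X,L)$. Constants implied by $O$ and $\ll$ may also depend on the data fixed in Construction \ref{cons}, but never on its parameter $P$.

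\section{Geometry of group compactifications} \label{sec:geometry}

In this section, we decompose $L$ into invariant divisors and compute their degrees on $\overline{U}_\theta$. We keep the assumptions of Theorem \ref{thm:curve} for the rest of the paper.

\subsection{Preliminaries}

Fix opposite Borel subgroups $B, B^-$ meeting in a split torus $T$. Let $\pi : H \to G$ be the simply connected cover of the derived group, and $2\rho$ the sum of the positive roots. We regard weights of $H$ as rational combinations of roots. For a simple root $\alpha$, let $W_\alpha$ be the $H$-module with fundamental highest weight $\omega_\alpha$, equipped with a Chevalley lattice. It gives a homomorphism $\phi_\alpha : G \to PGL(W_\alpha)$, whose image is the adjoint simple group to which $\alpha$ belongs.

The $B^- \times B$-stable prime divisors $E$ on $X$ are the boundary divisors $X_i$ and the \emph{colors} $D_\alpha = \overline{B^- s_\alpha B}$. A character $\chi$ of $T$ defines a rational function $f_\chi(u^-tu) = \chi(t)$.

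\begin{thm}[{\cite{Tim03}, \cite[\S\S17, 27]{Tim11}, \cite[Chapter 6]{BK}}] \label{thm:facts}
\leavevmode
\begin{enumerate}
\item The divisors $E$ generate $\mathrm{Pic}(X)$, with relations $\dv f_\chi = \sum_E \langle \varrho(E),\chi\rangle E$. Here $\varrho(D_\alpha) = \alpha^\vee$, and $\varrho(X_i) = -\lambda_i$ for a nonzero dominant cocharacter $\lambda_i$. At $s = 0$, the curve $s \mapsto \lambda_i(s)^{-1}$ meets the open orbit of $X_i$ transversally. Moreover, $-K_X \sim \sum_i X_i + 2\sum_\alpha D_\alpha$.

\item For each closed orbit $Y$, the character lattice has a basis $(e_{s,a})$, $1 \le a \le n_s$, divided into \emph{blocks} indexed by $s$, with the following property. The divisors $E \supset Y$ are the colors $E_{s,a}$, $a < n_s$, with simple root $e_{s,a}-e_{s,a+1}$ and coroot $e^*_{s,a}-e^*_{s,a+1}$, and boundary divisors $E_{s,n_s}$ with $\varrho(E_{s,n_s}) = e^*_{s,n_s}$. The complement of the remaining divisors is the product of two unipotent radicals and the slice $\prod_s \Mat_{n_s}$. As $Y$ varies, the cones spanned by $\{\varrho(E) : E \supset Y\}$ cover the antidominant chamber.

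\item An ample divisor $L$ is base point free, and
\begin{equation} \label{eq:L}
L \sim \sum_{E \not\supset Y} l_E E, \qquad l_E > 0.
\end{equation}
After linearizing $L$ for a finite cover of $G$, we have $V^\vee = \bigoplus_\nu \End(W_\nu)$, where $W_\nu$ is the simple module of highest weight $\nu$. Here $\nu$ runs over the dominant points of a Weyl-invariant polytope $\mathcal{P}$ in the coset of the character lattice containing the vertices. The orbit $Y$ corresponds to a dominant vertex $\nu_Y$, at which the edges have directions $e_{s,a}$. The number $\langle \alpha^\vee,\nu_Y\rangle$ is the coefficient of $D_\alpha$ in \eqref{eq:L}, and the eigensection of weight $\nu_Y+\chi$ has divisor $\sum l_E E + \dv f_\chi$.
\end{enumerate}
\end{thm}

Let $X' \subset X$ be the union of the orbits of codimension at most one. By equivariance, $\phi_\alpha$ extends to a morphism $X' \to \PP(\End W_\alpha)$, and $D_\alpha$ is the pullback of a hyperplane.

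\begin{lemma} \label{lem:va}
Every ample divisor $L$ on $X$ is very ample.
\end{lemma}

\begin{proof}
The morphism $\psi$ defined by $|L|$ is finite and equivariant. So it suffices to show that, for each $Y$, its fiber through the origin $y$ of the chart in Theorem \ref{thm:facts}(2) is a reduced point. By \eqref{eq:L}, this fiber lies in the chart. Being finite and $T \times T$-stable, it is supported at $y$.

The kernel of $d\psi_y$ is stable under the stabilizer of $y$, and it meets $T_yY$ trivially since $Y \to \psi(Y)$ is \'etale. As a module over the Levi subgroup, it is therefore a sum of some of the $\Mat_{n_s}$. If it is nonzero, it contains a nonzero vector fixed by the diagonal torus, that is, a vector tangent to $\overline{T}$. But each $\nu_Y+e_{s,a}$ is a weight of $\bigoplus W_\nu$, so the coordinates $e_{s,a}$ of $\overline{T}$ at $y$ are pulled back by $\psi$. This is a contradiction.
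\end{proof}

\subsection{Degrees on the root curve}

Let $\bar G$ be the adjoint simple quotient of $G$ to which $\theta$ belongs. We call $E$ \emph{visible} if $\varrho(E)$ is nontrivial in $\bar G$. Put
\[
\beta(E) := E \cdot \overline{U}_\theta, \qquad b_\alpha := \beta(D_\alpha), \qquad \bar\beta := \sum_{X_i \text{ visible}} \beta(X_i) + 2\sum_{D_\alpha \text{ visible}} b_\alpha .
\]
Fix a closed orbit $Y$ such that $-\theta^\vee = \sum_{E \supset Y} c_E\, \varrho(E)$ with integers $c_E \ge 0$, and put $c_E = 0$ for $E \not\supset Y$. Let $J$ be the set of simple roots $\alpha$ of $\bar G$ with $D_\alpha \not\supset Y$.

\begin{lemma} \label{lem:beta}
\leavevmode
\begin{enumerate}
\item We have $\beta(X_i) = c_{X_i}$ and $b_\alpha = c_{D_\alpha} + \langle\theta^\vee,\omega_\alpha\rangle$. Hence
\[
\lambda := \sum_i \beta(X_i)\lambda_i = \sum_\alpha b_\alpha \alpha^\vee, \qquad \beta(-K_X) = \sum_i \beta(X_i) + \langle\lambda,2\rho\rangle .
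\]
The divisors $E \not\supset Y$ with $\beta(E) > 0$ are the $D_\alpha$ with $\alpha \in J$, and $J \neq \emptyset$.
\item For $\alpha \in J$, we have $\beta(-K_X) \ge \bar\beta \ge 3b_\alpha$, and every nontrivial representation of $\bar G$ has dimension at least $3b_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The proposed values respect the relations of Theorem \ref{thm:facts}(1), so they define a linear form on $\mathrm{Pic}(X)$. On an ample $L$, its value is $\langle\theta^\vee,\nu_Y\rangle$. Every highest weight $\nu = \nu_Y+\chi$ satisfies $\langle\varrho(E),\chi\rangle \ge 0$ for $E \supset Y$, so this value is $\max_\nu \langle\theta^\vee,\nu\rangle$. This is the degree of the polynomial map $U_\theta \to \bigoplus \End(W_\nu)$, namely $L \cdot \overline{U}_\theta$. Ample classes generate $\mathrm{Pic}(X)$, so the formulas follow. Since $\beta(L) > 0$, the set $J$ is not empty.

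(2) Since $\lambda$ is dominant,
\begin{equation} \label{eq:adjacent}
2b_{\alpha'} \ge b_\alpha \quad\text{for adjacent simple roots } \alpha, \alpha'.
\end{equation}
This gives $\bar\beta \ge 3b_\alpha$ if $\bar G$ has rank at least $2$. In rank $1$, we have $b_\alpha = 1$, and some visible $X_i$ has $\beta(X_i) \ge 1$ because $\lambda$ is nontrivial in $\bar G$.

For $\alpha \in J$, the number $b_\alpha$ is a coefficient of $\theta^\vee$. It is $1$ in types $A$ and $C$, where a nontrivial representation of the adjoint group has dimension at least $3$. It is at most $2$ in types $B_n$ ($n \ge 3$), $D_n$ ($n \ge 4$) and $G_2$, where the dimension is at least $7$. It is at most $6$ in the other types, where the dimension is at least $26$.
\end{proof}

We shall also need coordinates on the fibers of $G \to \bar G$. Put $\delta_s := \beta(E_{s,1})$. We call the block $s$ \emph{hidden} if $E_{s,1}$ is not visible and $\delta_s > 0$.

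\begin{lemma} \label{lem:hidden}
\leavevmode
\begin{enumerate}
\item Every $E$ with $\beta(E) > 0$ is visible or belongs to a hidden block. The roots of a hidden block with $n_s \ge 2$ are all the simple roots of a simple factor. Moreover, $\sum_{s \text{ hidden}} n_s^2\delta_s < \beta(-K_X)$.
\item For each hidden block $s$, there are integers $l_{s,E} \ge 0$ such that
\begin{equation} \label{eq:Ls}
L \sim E_{s,1} + \sum_{E \not\supset Y} l_{s,E} E.
\end{equation}
\item If $2\delta_s \ge \beta(-K_X)$ for some hidden block, then Theorem \ref{thm:curve} holds for $(X,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $E_{s,1}$ is visible, so is its whole block. Otherwise $\theta^\vee$ is orthogonal to the roots of the block, and
\[
\beta(E_{s,a}) = -\langle\theta^\vee,e_{s,1}+\dots+e_{s,a}\rangle = a\delta_s.
\]
This gives the first claim. By \eqref{eq:adjacent}, if $b_\alpha > 0$ for one simple root of a factor, then this holds for all of them. For a factor other than $\bar G$, all its colors then contain $Y$, which gives the second claim. Finally, a hidden block contributes $n_s\delta_s + 2\sum_{a<n_s} a\delta_s = n_s^2\delta_s$ to $\beta(-K_X)$, and $J$ contributes positively.

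(2) It suffices to show that the edge of $\mathcal{P}$ leaving $\nu_Y$ in the direction $e_{s,1}$ stays in the dominant chamber; then we take the eigensection of weight $\nu_Y+e_{s,1}$. Otherwise the edge crosses the wall of a simple root $\alpha$. We have $D_\alpha \not\supset Y$ by Theorem \ref{thm:facts}(2), so the crossing is at an interior point of the edge. The reflection $s_\alpha$ then reverses the edge, and $e_{s,1}$ is proportional to $\alpha$. As $\langle\theta^\vee,e_{s,1}\rangle \ne 0$, the root $\alpha$ belongs to $\bar G$. As $\langle\varrho(E_{s,1}),e_{s,1}\rangle = 1$, the divisor $E_{s,1}$ is visible, a contradiction.

(3) By (1), we have $n_s = 1$, say $E_{s,1} = X_i$. The cocharacter $\lambda_i = -e_{s,1}^*$ is central. Indeed, it is trivial in $\bar G$. If it were nontrivial on another simple factor, then so would be $\lambda$. All simple roots of that factor would then lie in other blocks, and $\lambda_i$ vanishes on these.

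Since $\beta(L-2X_i) < 0$, eigensections of $L$ vanish along $X_i$ to order $0$ or $1$, and both orders occur by (2). Thus $V = V_0 \oplus V_1$, where $\lambda_i$ acts on the two nonzero summands with consecutive weights. Let $F = F_0+F_1$ with $F_0, F_1 \ne 0$, and choose $g \in G(\QQ)$ at which neither vanishes. The equation $F(\lambda_i(t)g) = 0$ is linear in $t$ and has a solution $t \in \QQ^\times$. The same holds over each $\QQ_v$, so all the densities are $1$.
\end{proof}

From now on, we therefore assume that
\begin{equation} \label{eq:small}
2\delta_s < \beta(-K_X) \quad \text{for every hidden block } s.
\end{equation}

\section{Products of Hecke points} \label{sec:hecke}

In this section, we construct a random point of $G(\QQ)$ whose heights are governed by $\beta$. We then estimate its kernel lattices and its distance to a given point.

\subsection{Automorphic method: equidistribution}

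Let $\mu_1,\dots,\mu_m$ be a list of dominant cocharacters, and $H' \subset H$ the product of the simple factors on which some $\mu_j$ acts nontrivially. We give $K_p := H'(\ZZ_p)$ and $H'(\QQ)\backslash H'(\AA)$ volume $1$. A \emph{box} is a nonempty, open, relatively compact subset of $H'(\AA)$ with negligible boundary that is a product over the places and over the simple factors. An example is $\Omega(r,q)$, the product of the real $r$-neighborhood of $1$ and the principal congruence subgroup of level $q$.

For distinct primes $\bp = (p_1,\dots,p_m)$, put $t := \prod_j \mu_j(p_j)^{-1}$. Let $\tau$ be the automorphism of $H'$ induced by conjugation by $t$. Over $\RR$, it is conjugation by an element $a$ of the identity component of the real maximal torus of $H'$. Put
\[
\mathcal{H} := \{h \in H'(\QQ) : h \in K_p\tau(K_p) \text{ for } p \in \bp\}, \qquad \deg t := \prod_{p \in \bp}[K_p : K_p \cap \tau(K_p)] \asymp \prod_j p_j^{\langle\mu_j,2\rho\rangle}.
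\]
Let $\hat h \in H'(\AA)$ have components $ha$ at $\infty$, $1$ at $\bp$, and $h$ elsewhere.

\begin{lemma} \label{lem:equi}
There is $\epsilon_0 > 0$, depending only on $G$, such that the following hold as $p_0 := \min \bp \to \infty$.
\begin{enumerate}
\item For a fixed box $\Omega$, we have $\#\{h \in \mathcal{H} : \hat h \in \Omega\} = (\vol\Omega+o(1))\deg t$.
\item For $z$ in a fixed compact set, $0 < r \le 1$, and $q$ prime to $\bp$,
\[
\#\{h \in \mathcal{H} : \hat h \in z\,\Omega(r,q)\} \ll (\vol\Omega(r,q)+p_0^{-\epsilon_0})\deg t .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the uniform spectral gap for a split, simply connected, almost simple group over $\QQ$. On the orthogonal complement of the constants in $L^2$ of its adelic quotient, averaging over any double coset $K_pgK_p \ne K_p$ has norm $O(p^{-2\epsilon_0})$, uniformly in $p$ and $g$. See \cite{COU} and \cite[\S3]{GMO}; the bound rests on \cite{Oh} in rank at least $2$ and on \cite{GJ} for $SL_2$. We may take $\epsilon_0 \le 1/2$.

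Let $\mathsf{P}$ and $\mathsf{P}'$ be the projections onto the invariants of $K_p$ and of $\tau(K_p)$, where $p = p_j$ and $\mu_j$ is nontrivial on the simple factor at hand. Then $\mathsf{P}\mathsf{P}'\mathsf{P}$ is an average of double coset operators in which the trivial one has weight at most $1/p$. So $\|\mathsf{P}\mathsf{P}'\| \ll p^{-\epsilon_0}$ on the complement of the constants. Taking tensor products, we get the bound $O(p_0^{-\epsilon_0})$ for $H'$ and the projections at all of $\bp$.

Let $U = \Omega(r,q)$ with $r$ small, and assume $z_p = 1$ for $p \in \bp$. Both $U$ and $\tau(U)az^{-1}$ embed in $H'(\QQ)\backslash H'(\AA)$. Unfolding the volume of the intersection of their images, we get
\[
\frac{1}{\deg t}\sum_{h \in \mathcal{H}} \vol(U \cap \hat hUz^{-1}) = (\vol U)^2 + O(p_0^{-\epsilon_0}\vol U).
\]
A summand is $\gg \vol U$ when $\hat h \in z\,\Omega(cr,q)$ for a small fixed $c$, which gives (2). For (1), integrate over $z$ in boxes slightly larger and slightly smaller than $\Omega$. Then let $p_0 \to \infty$, and finally shrink $U$.
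\end{proof}

We use two lists. The \emph{main list} contains each $\lambda_i$ exactly $\beta(X_i)$ times, so its sum is $\lambda$. The \emph{auxiliary list} is a fixed list of the $\lambda_i$ that contains each of them and whose sum lies in the span of the coroots. It exists because no nontrivial character of $G$ is regular on $X$. It has $H' = H$, since no nonconstant matrix coefficient of an adjoint simple quotient is regular on $X$.

Let $\Sigma \ni \infty$ be a finite set of places, so large that all objects of Section \ref{sec:geometry} spread out, with the stated properties, over the ring $\ZZ_\Sigma$ of $\Sigma$-integers.

\begin{construction} \label{cons}
Fix $\Sigma$, an element $t_0 \in T(\ZZ_\Sigma)$, and positive integers $k_0$ and $k$. Let $P \to \infty$, and put
\[
R := P^{k_0}, \qquad Q := P^{k}.
\]
A \emph{round} consists of choosing each $p_j$ uniformly and independently from a given set of primes, and then $h$ uniformly from $\{h \in \mathcal{H} : \hat h \in \Omega\}$. Its outcome is $\gamma = \pi(h)t \in G(\QQ)$. We perform $k+1$ independent rounds, with all the sets of primes pairwise disjoint.
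\begin{itemize}
\item The rounds $\gamma_1,\dots,\gamma_k$ use the main list. Their primes satisfy $p/P \to 1$ in $\RR$ and $p \to 1$ in each $\ZZ_\ell$, and their boxes $\Omega(r,q)$ shrink to $\{1\}$.
\item The round $\gamma_0$ uses the auxiliary list and a fixed box $\Omega$ with $\Omega_p = H(\ZZ_p)$ for $p \notin \Sigma$. Its primes satisfy $p_j/R \to u_{j,\infty}$ and $p_j \to u_{j,\ell}$, for fixed $u_{j,\infty} > 0$ and $u_{j,\ell} \in \ZZ_\ell^\times$.
\end{itemize}
By the prime number theorem in progressions and a diagonal argument, we may let these limits be approached so slowly that the sets of primes have $P^{1-o(1)}$, resp.\ $R^{1-o(1)}$, elements, and that there are $P^{-o(1)}\deg t$ choices of $h$. Put
\[
x^{(j)} := \gamma_j\cdots\gamma_1t_0 \quad (0 \le j \le k), \qquad x := \gamma_0x^{(k)} .
\]
\end{construction}

Given the primes of a round, each of the tuples of cosets $(K_ph)_{p \in \bp}$ and $(h\tau(K_p))_{p \in \bp}$ determines $h$ up to $O(1)$ choices. Indeed, for two choices, $h'h^{-1}$, resp.\ $\tau^{-1}(h^{-1}h')$, is a rational point in a fixed compact subset of $H'(\AA)$. Therefore
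\begin{equation} \label{eq:flat}
\text{the law of either tuple is at most $P^{o(1)}$ times the uniform law.}
\end{equation}

For $g \in G(\QQ)$, let $g_\alpha$ be a primitive integral matrix representing $\phi_\alpha(g)$, and $g_L \in V_\ZZ^\vee$ a primitive vector representing $g$. Put $x_{D_\alpha} := x_\alpha$, and let $x_{X_i}$ be the product of the chosen primes whose cocharacter is $\lambda_i$. We call these primes visible if $X_i$ is visible.

\begin{lemma} \label{lem:point}
\leavevmode
\begin{enumerate}
\item The law of $x$ converges weakly on $\prod_v X(\QQ_v)$ to a product $\nu = \bigotimes \nu_v$. Here $\nu_v$ is the image of the normalized Haar measure on $\Omega_v$ under $h \mapsto \pi(h)\xi_v$, with $\xi_v \in G(\QQ_v)$ integral for $v \notin \Sigma$. Given any $g_v \in G(\QQ_v)$ for $v \in \Sigma$, we can choose $t_0$, the $u_{j,v}$ and $\Omega$ so that $g_v \in \pi(\Omega_v)\xi_v$.
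\item Each value of $x$ has probability at most $Q^{-\beta(-K_X)}P^{o(1)}$. Each value of the image of $x^{(j)}$ in $\bar G$ has probability at most $P^{-j\bar\beta+o(1)}$.
\item We have $|x^{(j)}_\alpha| \asymp P^{jb_\alpha}$ and $Q^{\beta(E)} \ll |x_E| \le Q^{\beta(E)}R^C$.
\item Let $L \sim \sum n_EE$ be one of \eqref{eq:L} and \eqref{eq:Ls}. Then $|x_L| \asymp \prod |x_E|^{n_E}$, and there is a fixed integral linear map $\iota$ with values in $V_\ZZ$ such that
\[
(\iota F')(x_L) = c\, F'\Big(\bigotimes_E x_E^{\otimes n_E}\Big)
\]
for all linear forms $F'$, where $c = c(x)$ is a nonzero integer of size $O(1)$.
\item For two values $x,y$ of the random point, $\Gamma(x_L,y_L) \ll \Gamma(x_\alpha,y_\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over $\RR$, we have $\gamma = \pi(ha) \cdot \pi(a)^{-1}t$. The second factor lies in the identity component of the real center, so it is determined by its image in $G^{\mathrm{ab}}$. The sum of each list is trivial in $G^{\mathrm{ab}}$, so this image depends only on the ratios $p_j/P$, resp.\ $p_j/R$. Hence $\gamma_1,\dots,\gamma_k \to 1$ at every place, and Lemma \ref{lem:equi}(1) applied to $\gamma_0$ gives the limit.

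For the last claim, write $g_v \in \pi(H(\QQ_v))t_v$ with $t_v \in T(\QQ_v)$. Choose $t_0$ so that $t_vt_0^{-1}$ is integral at the primes of $\Sigma$ and positive at $\infty$. The $\lambda_i$ and the coroots generate the cocharacter lattice, by Theorem \ref{thm:facts}(2). So suitable $u_{j,v}$ give $g_v \in \pi(H(\QQ_v))\xi_v$, and we choose $\Omega$ accordingly.

(2) Let $p$ run over the sets of primes allotted to the leftmost round of a product. The cosets of the product modulo $G(\ZZ_p)$ on the right are those of this round, and they determine its outcome up to $O(1)$ choices. By induction, a product determines all its factors up to $O(1)$ choices. The same holds in $\bar G$. A main round determines its primes, so each outcome has probability at most $P^{-m-\langle\lambda,2\rho\rangle+o(1)} = P^{-\beta(-K_X)+o(1)}$. Its image in $\bar G$ determines the visible primes and, up to the center, the component of $h$ in the factor covering $\bar G$. This gives $P^{-\bar\beta+o(1)}$.

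(3) At a chosen prime with cocharacter $\mu$, the elementary divisors of $x_\alpha$ are $p^{\langle\mu,\omega_\alpha-\chi\rangle}$, where $\chi$ runs over the weights of $W_\alpha$. At the places of $\Sigma$, the point $x$ stays in a compact set, and at the remaining primes it is integral. Thus $|x_\alpha| \asymp |\det x_\alpha|^{1/\dim W_\alpha} \asymp \prod p^{\langle\mu,\omega_\alpha\rangle}$, and likewise for $x^{(j)}$. The case $E = X_i$ is clear.

(4) By Theorem \ref{thm:facts}(1), $x$ is a $\ZZ_\Sigma$-point of $X'$ that meets $X_i$ in the ideal $(x_{X_i})$. Take for $\iota$ the multiplication of sections, with denominators cleared. Then $c$ is a unit outside $\Sigma$. Compactness at $\Sigma$ gives $|c|_p \asymp 1$ for $p \in \Sigma$, and then the estimate for $|x_L|$.

(5) For $p \notin \Sigma$, Lemma \ref{lem:va} shows that a congruence between the points $x_L$ and $y_L$ is a congruence in $X'$. Hence $d_p(x_\alpha,y_\alpha) \le d_p(x_L,y_L)$. At the places of $\Sigma$, the map $\phi_\alpha$ is Lipschitz on compact sets.
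\end{proof}

\subsection{Short bases of kernel lattices}

Let $\alpha \in J$, and let $H$ act on $\End W_\alpha$ by left multiplication. For a subspace $\Pi$ of dimension $r+1$ and a dominant cocharacter $\mu$, let $w_\mu(\Pi)$ be the maximum of $\langle\mu,\chi\rangle$ over the weights $\chi$ of the $H$-module generated by the line $\bigwedge^{r+1}\Pi$.

\begin{lemma} \label{lem:slope}
If $\Pi$ contains an invertible matrix, then the sum over the main list satisfies
\[
\sum_j w_{\mu_j}(\Pi) \ge b_\alpha - r/3 .
\]
\end{lemma}

\begin{proof}
We work over $\CC$. The number $w_\mu$ is invariant under left multiplication by $H$ and right multiplication by $GL(W_\alpha)$, so we may assume $1 \in \Pi$. We have $w_\mu \ge 0$, since the weights of an $H$-module sum to zero, and $w_\mu(\CC 1) = \langle\mu,\omega_\alpha\rangle$.

For general $h \in H$, the number $w_\mu(\Pi)$ is the sum of the jumps of the filtration induced on $h\Pi$ by the increasing $\mu$-weight filtration. Consequently,
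\[
w_\mu(\Pi+\Pi') + w_\mu(\Pi \cap \Pi') \le w_\mu(\Pi) + w_\mu(\Pi').
\]
So among the subspaces $\Pi \supsetneq \CC 1$ that minimize the slope $(w_\mu(\Pi)-w_\mu(\CC 1))/(\dim\Pi-1)$, there is a largest one, $\Pi_0$. It is stable under conjugation by $\bar G$. By Schur's lemma, $\Pi_0/\CC 1$ is a nontrivial representation, so its dimension is at least $3b_\alpha$ by Lemma \ref{lem:beta}(2). Thus every slope is at least $-\langle\mu,\omega_\alpha\rangle/(3b_\alpha)$. Now sum over the list, using $\langle\lambda,\omega_\alpha\rangle = b_\alpha$.
\end{proof}

\begin{thm} \label{thm:kernel}
With probability $1-o(1)$, for all $\alpha \in J$ and $0 \le j \le k$,
\begin{equation} \label{eq:good}
\Ht(\Pi) \ge P^{j(b_\alpha-1/3)-C} \quad\text{for every rational plane } \Pi \ni x^{(j)}_\alpha .
\end{equation}
In this event, rational planes through $x_\alpha$ have height at least $Q^{b_\alpha-1/3}R^{-C}$, and $\lmax(x_\alpha) \le Q^{1/3}R^C$.
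\end{thm}

\begin{proof}
Write $\mathsf{h} = \log_P\Ht$. Let $\gamma$ be a main round, and $\Pi$ a rational subspace with primitive Pl\"ucker vector $\zeta$. Normalize $\phi_\alpha(\gamma)$ to have determinant $1$. By the product formula,
\[
\mathsf{h}(\gamma\Pi)-\mathsf{h}(\Pi) = \sum_{p \in \bp}\log_P|\gamma\zeta|_p + o(1),
\]
which is bounded by a constant $C$, uniformly in $\Pi$.

Now fix $\Pi$ with $\mathsf{h}(\Pi) = O(1)$. At $p = p_j$, write $\gamma = \pi(\kappa)t\pi(\kappa')$ with $\kappa,\kappa' \in K_p$. Then $|\gamma\zeta|_p \ge p^{w_{\mu_j}(\Pi)}$ unless a certain coordinate of $\kappa'\zeta$ vanishes modulo $p$. This coordinate is a nonzero function of $\kappa'$ in a fixed finite-dimensional space, with integer coefficients of size $P^{O(1)}$. It vanishes identically modulo only $O(1)$ primes $p \asymp P$. For the other primes, it vanishes on a proportion $O(1/p)$ of $H'(\mathbb{F}_p)$. By \eqref{eq:flat} and Lemma \ref{lem:slope}, if $\Pi$ contains an invertible matrix, then
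\begin{equation} \label{eq:drift}
\mathsf{h}(\gamma\Pi) \ge \mathsf{h}(\Pi)+b_\alpha-r/3-o(1) \quad\text{with probability } 1-o(1).
\end{equation}

Let $n+1 = \dim\End W_\alpha$. For a rational subspace $\Pi \ni x^{(j)}_\alpha$ of dimension $r+1$, put
\[
\psi_j(\Pi) := \mathsf{h}(\Pi)-j(b_\alpha-r/3)+C_0r(n-r).
\]
Choose the constant $C_0$ so large that always $\psi_{j+1}(\gamma_{j+1}\Pi) \ge \psi_j(\Pi)-C_0$. We show by induction that $\psi_j \ge -o(1)$ on all such $\Pi$, with probability $1-o(1)$. This is clear for $j = 0$. Suppose that $\psi_j \ge -\epsilon$. We have $\mathsf{h}(\Pi)+\mathsf{h}(\Pi') \ge \mathsf{h}(\Pi\cap\Pi')+\mathsf{h}(\Pi+\Pi')$ by \cite[Chapter I, Lemma 8A]{Schmidt}. By the concavity of $r(n-r)$, distinct subspaces of the same dimension satisfy
\[
\psi_j(\Pi)+\psi_j(\Pi') \ge 2C_0-2\epsilon .
\]
So in each dimension, at most one $\Pi$ has $\psi_j(\Pi) < C_0-\epsilon$. It has $\mathsf{h}(\Pi) = O(1)$ and is independent of $\gamma_{j+1}$, so \eqref{eq:drift} applies to it. For all other $\Pi$, we have $\psi_{j+1}(\gamma_{j+1}\Pi) \ge -\epsilon$. This completes the induction, and $r = 1$ gives \eqref{eq:good}.

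Multiplication by $\gamma_0$ changes heights by a factor of at most $R^C$. Finally, the lattice of forms vanishing at $x_\alpha$ is dual to $\ZZ^{n+1}/\ZZ x_\alpha$, whose shortest nonzero vector has length $\min_\Pi \Ht(\Pi)/|x_\alpha|$, the minimum being over planes through $x_\alpha$. Mahler's transference theorem gives the bound for $\lmax(x_\alpha)$.
\end{proof}

Let $\nu_P$ be the law of $x$ restricted to the event \eqref{eq:good}. It has mass $1-o(1)$, and it still converges to $\nu$.

\subsection{Spacing}

From now on we fix $\alpha \in J$, and write $b = b_\alpha$, $W = W_\alpha$ and $\Gamma(x,y) = \Gamma(x_\alpha,y_\alpha)$. Thus $\Gamma(x,y) = \infty$ exactly when $x$ and $y$ have the same image in $\bar G$.

\begin{lemma} \label{lem:orbit}
Let $p$ be large, $e \ge 1$, and $W_p = W_{\ZZ_p}$.
\begin{enumerate}
\item Every $H(\ZZ_p)$-orbit in $\PP(W)(\ZZ/p^e)$ has at least $p^e$ elements.
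\item Let $\mu$ be dominant, and let $g$ act on the weight space $W_\chi$ by $p^{\langle\mu,\omega_\alpha-\chi\rangle}$. Let $p^{m_p}$ be the largest of these numbers. Then the $H(\ZZ_p)$-orbit of the lattice $gW_p+p^eW_p$ has at least $p^{\min(e,m_p)}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $p$, an integral nilpotent $Z$ preserves a lattice if and only if $\exp Z$ does. For (1), apply this to the lattice $\ZZ_pw+p^eW_p$, where $w$ represents the point, and to the multiples of a root vector that does not preserve the line of $w$ modulo $p$.

For (2), the lattice is $\bigoplus p^{f(\chi)}W_\chi$ with $f(\chi) = \min(e,\langle\mu,\omega_\alpha-\chi\rangle)$. Let $s_{\alpha_1}\cdots s_{\alpha_l}$ be a reduced word for the longest element of the Weyl group, and put $\chi_j = s_{\alpha_1}\cdots s_{\alpha_j}\omega_\alpha$. Since $\omega_\alpha$ is fundamental, $\chi_j-\chi_{j-1}$ is either $0$ or a negative root, and these roots are distinct. The corresponding root vector maps the line $W_{\chi_{j-1}}$ isomorphically onto $W_{\chi_j}$. So if an element $Z$ of the negative nilpotent subalgebra preserves the lattice, its coefficient at this root is divisible by $p^{f(\chi_j)-f(\chi_{j-1})}$. The exponential preserves measure, so the stabilizer has index at least $p^{f(\chi_l)} = p^{\min(e,m_p)}$ in the negative unipotent group.
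\end{proof}

\begin{thm} \label{thm:spacing}
There are $\eta > 0$ and $k_0$, depending only on $(G,X,L)$, such that the following holds for every sufficiently large $k$. For all $M \ge 1$ and every value $z$ of the random point,
\[
\nu_P\{x : M \le \Gamma(x,z) < 2M\} \ll M^{-1-\eta}.
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:kernel} and $b \ge 1$, we may assume that $M \le Q^{4b/3}R^C$. We split the event according to $q = \gcd(x_\alpha\wedge z_\alpha)$. Then $q \le 2M$, the two matrices are proportional modulo $q$, and $d_\infty(x_\alpha,z_\alpha) \le q/M$.

Write $q = q_0q_1$, where $q_1 = \prod p^{e_p}$ is the part supported on the visible primes of $z$. There are $O(1)$ possible $q_1$. Outside $\Sigma$, the matrix $x_\alpha$ is singular modulo $p$ exactly when $p$ is a visible prime of $x$. So the visible primes of $x$ dividing $q$ are exactly the primes dividing $q_1$. Each has an exponent $m_p$ as in Lemma \ref{lem:orbit}(2), with $1 \le m_p \le C$. Choose $0 < \eta_1 \le 1/5$ with $\eta_1m_p \le 1$ for all possible $m_p$.

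\emph{Fine scales.} For $0 \le j \le k$, write $x = \gamma x^{(j)}$. Let $\ell_j$ be the product of $p^{\min(e_p,m_p)}$ over the primes $p \mid q_1$ allotted to the rounds making up $\gamma$, and put $M_j = M/\ell_j$. The numbers $M_j$ are nondecreasing, and $q_0 \le 2M_j$.

Each $p \mid \ell_j$ has to be chosen, which has probability $p^{-1+o(1)}$. Moreover, we need
\[
\gamma_\alpha W_p+p^{e_p}W_p = z_\alpha W_p+p^{e_p}W_p.
\]
Reveal the rounds from left to right. This is then a condition on the coset $h\tau(K_p)$ of the round containing $p$. By \eqref{eq:flat} and Lemma \ref{lem:orbit}(2), $\gamma$ meets all these requirements with probability at most
\[
P^{o(1)}\ell_j^{-1}\prod_{p \mid \ell_j}p^{-1} \le P^{o(1)}\ell_j^{-1-\eta_1}.
\]

Fix such a $\gamma$, and let $y,y'$ be two values of $x^{(j)}$ that lead to the event. Undoing $\gamma$ loses at most $p^{m_p}$ from the congruence at $p \mid \ell_j$, and a bounded factor at $\Sigma$. Hence $\Gamma(y,y') \gg (q/\ell_j)(M/q) = M_j$. On the other hand, \eqref{eq:good} gives $\Gamma(y,y') \le P^{4jb/3+C}$ if $y$ and $y'$ differ in $\bar G$. So there is a constant $C'$ such that the image of $x^{(j)}$ in $\bar G$ is determined whenever $M_j > P^{4jb/3+C'}$.

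Take the largest such $j$, or $j = 0$ if there is none. By Lemmas \ref{lem:point}(2) and \ref{lem:beta}(2), the image takes the required value with probability at most $P^{-3jb+o(1)}$. We claim that $P^{-3jb} \le P^CM_j^{-11/5}$. Note that $\frac43\cdot\frac{11}{5} < 3$. For $j < k$, the claim follows from $M_j \le M_{j+1} \le P^{4jb/3+C}$. For $j = k$, it follows from $M \le Q^{4b/3}R^C$ once $k$ is large in terms of $k_0$. Thus a given $q$ contributes at most
\[
P^C\ell_j^{-1-\eta_1}M_j^{-11/5} \ll P^Cq_0^{-1}M^{-1-\eta_1}.
\]
The sum over $q$ is at most $P^{C_1}M^{-1-\eta_1}$, where $C_1$ is independent of $k_0$ and $k$. This proves the theorem for $M \ge P^{C_2}$, where $C_2 = 2C_1/\eta_1$.

\emph{Coarse scales.} Let $M < P^{C_2}$, and choose $k_0 > C_2\dim H/\epsilon_0$. Then $q$ is prime to the primes of $\gamma_0$, and $R^{-\epsilon_0} \ll \vol\Omega(r,q)$ for $r = \min(1,q/M)$. Condition on $x^{(k)}$ and on the primes of $\gamma_0$. The event is then a condition on $\hat h \in \Omega$. Cover it by translates of $\Omega(r,q)$ with bounded overlap. By Lemma \ref{lem:equi}(2), its probability is at most a constant times the Haar measure of this cover.

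As $\dim\bar G \ge 3$, the real place contributes $O((q/M)^3)$ to this measure, and each $p^e \,\|\, q_0$ contributes $O(p^{-3e})$. Each $p \mid q_1$ contributes at most $p^{-e_p}$, by Lemma \ref{lem:orbit}(1) applied to a column that is nonzero modulo $p$. Summing over $q_0$, we get
\[
\ll \sum_{q_0 \le 2M/q_1}(q_0q_1/M)^3q_0^{-5/2}q_1^{-1} \ll (M/q_1)^{-3/2}q_1^{-1}.
\]
For $q_1 = 1$, this is $M^{-3/2}$. For $q_1 > 1$, it is $O(M^{-1})$, and in addition $x^{(k)}$ must use a prescribed prime. That has probability at most $P^{-1/2} \le M^{-1/(2C_2)}$.
\end{proof}

\section{The Hasse principle for random hypersurfaces} \label{sec:hasse}

We now count the points of Section \ref{sec:hecke} that lie on a random member of $|L|$.

\subsection{Setup}

Take $k_0$ and $\eta$ from Theorem \ref{thm:spacing}. Then take $k$ so large that this theorem applies and that each factor $R^C$ below is at most $Q^{\min(\eta,1)/100}$. Given the bound $N \to \infty$ for the coefficients, define $P$ by
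\[
N = Q^{\beta(-K_X-L)-1/10}, \qquad\text{and put}\qquad \Theta := NQ^{\beta(L)} = Q^{\beta(-K_X)-1/10}.
\]
By assumption, $\beta(-K_X-L)$ is a positive integer, so $N \ge Q^{9/10}$.

Let $u_x$ be the tensor product of the $x_E^{\otimes l_E}$ over the colors $E$ in \eqref{eq:L}. It is primitive. The boundary divisors in \eqref{eq:L} have $\beta = 0$, so Lemma \ref{lem:point} gives
\begin{equation} \label{eq:iota}
(\iota F')(x_L) = c_xF'(u_x), \qquad 0 < |c_x| \le R^C, \qquad |x_L| \asymp |c_x||u_x|
\end{equation}
for an integer $c_x$. Also $\Gamma(u_x,u_y) \le \Gamma(x,y)$, since $x_\alpha$ is a factor of $u_x$.

\begin{lemma} \label{lem:pairs}
The following hold uniformly for $x,y$ in the support of $\nu_P$.
\begin{enumerate}
\item If $u$ is a tensor product of boundedly many $x_E$ with $E \not\supset Y$ a color, then $\lmax(u) \le Q^{1/3}R^C$.
\item If $\Gamma(x,y) < \infty$, then $\lmax(u_x,u_y) = o(N)$.
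\item We have $\lmax(x_L) = o(N)$. If $\Gamma(x,y) \le Q^{1/2}$, then $\lmax(x_L,y_L) = o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For one factor, use Theorem \ref{thm:kernel} if $\beta(E) > 0$, and $|x_E| \le R^C$ otherwise. In general, the annihilator of $u$ is spanned by tensor products of a short form killing one factor with coordinate forms on the other factors.

(2) The matrices $x_{\alpha'}$ and $y_{\alpha'}$ are independent for all $\alpha' \in J$. Suppose first that $u_x$ has at least two factors indexed by $J$. Write $u_x = u_1\otimes u_2$ and $u_y = u_1'\otimes u_2'$ with $u_i,u_i'$ independent. Completing these pairs to bases, we see that the annihilator of $u_x$ and $u_y$ is
\[
u_1^\perp\otimes u_2'^{\perp} + u_1'^{\perp}\otimes u_2^\perp .
\]
So $\lmax(u_x,u_y) \le Q^{2/3}R^C$ by (1). In the remaining case, $\beta(L) = b$, so $\beta(-K_X-L) \ge 2b \ge b+1$ by Lemma \ref{lem:beta}(2). If the $\xi_i$ are short forms spanning $u_x^\perp$, the annihilator is spanned by the $\xi_i(u_y)\xi_j-\xi_j(u_y)\xi_i$. These have length at most $Q^{b+2/3}R^C = o(N)$.

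(3) Let $F$ be a basis vector of $V_\ZZ$, and put $q = \gcd(u_x\wedge u_y)$. The values $(F'(u_x),F'(u_y))$ of integral forms $F'$ include $q\ZZ^2$. By \eqref{eq:iota}, there is an integral $F'$ such that $c_xc_yqF-\iota F'$ vanishes at $x_L$ and $y_L$. There is a real solution of norm $O(|c_xc_y|\Gamma(u_x,u_y))$, so we may take
\[
|F'| \ll Q^{1/2}R^C+\lmax(u_x,u_y) = o(N).
\]
These vectors $c_xc_yqF-\iota F'$, together with the images under $\iota$ of the short forms from (2), span the annihilator of $x_L$ and $y_L$. The argument for one point is the same, using $c_xF$ and (1).
\end{proof}

We also need local densities. Put $V_\Sigma = V_\RR\times\prod_{p \in \Sigma}V_{\ZZ_p}$, and let $\Phi$ be a continuous function on $V_\Sigma$ with compact support. For $x,y \in \prod_v X(\QQ_v)$, let $I(\Phi;x)$ be the integral of $\Phi$ over the sections vanishing at $x$. Here we use the Euclidean measure at $\infty$ and Haar probability measures at the primes. Let $I(\Phi;x,y)$ be the analogous integral for two points, multiplied by $\prod_{v \in \Sigma}d_v(x_L,y_L)^{-1}$.

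A ball of radius $r$ has $\nu_v$-measure $O(r^3)$, with a constant depending only on $(G,X,L)$ when $v \notin \Sigma$. So $d_v^{-1}$ is integrable for $\nu_v\otimes\nu_v$, and
\begin{equation} \label{eq:tail}
\prod_{p \notin \Sigma}\iint d_p^{-1}\,d\nu_p\,d\nu_p \le \mathfrak{S}_\Sigma := \prod_{p \notin \Sigma}(1+Cp^{-2}).
\end{equation}
Represent points by unit vectors, and put
\[
\sigma_\epsilon(F) := \prod_{v \in \Sigma}\frac{\nu_v\{x : |F_v(x)|_v \le \epsilon\}}{\vol\{s \in \QQ_v : |s|_v \le \epsilon\}} .
\]
By Fubini's theorem and dominated convergence, $\int\Phi\sigma_\epsilon\sigma_{\epsilon'} \to \iint I(\Phi;x,y)\,d\nu\,d\nu$ as $\epsilon,\epsilon' \to 0$. Hence $\sigma_\epsilon$ converges in $L^2_{\mathrm{loc}}$ to a function $\sigma$ with
\begin{equation} \label{eq:sigma}
\int\Phi\sigma = \int I(\Phi;x)\,d\nu, \qquad \int\Phi\sigma^2 = \iint I(\Phi;x,y)\,d\nu\,d\nu .
\end{equation}
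Let $\Ocal \subset V_\Sigma$ be the set of $F$ such that, for each $v \in \Sigma$, the function $h \mapsto F_v(\pi(h)\xi_v)$ has a zero in $\Omega_v$ with nonzero differential. By the implicit function theorem, $\Ocal$ is open and $\liminf\sigma_\epsilon > 0$ on it. Thus $\sigma > 0$ almost everywhere on $\Ocal$.

\subsection{Proof of Theorem \ref{thm:curve}}

We map $F \in V_\ZZ$ to $(F/N,(F)_p) \in V_\Sigma$, and write $\EE$ for $N^{-\dim V}\sum_{F \in V_\ZZ}$. Our counting function is
\[
\Ncal(F) := \sum_{x \in S_F(\QQ)} N|x_L|\,\nu_P(\{x\}).
\]

\begin{prop} \label{prop:moments}
As $N \to \infty$,
\[
\EE[\Phi\Ncal] \to \int\Phi\sigma \qquad\text{and}\qquad \limsup\EE[\Phi^2\Ncal^2] \le \mathfrak{S}_\Sigma\int\Phi^2\sigma^2 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:pairs}(3), the sum of $\Phi$ over the kernel lattice of $x_L$ is a Riemann sum with mesh $o(1)$. Hence $\EE[\Phi\Ncal] = \int I(\Phi;x)\,d\nu_P+o(1)$, and the first claim follows from \eqref{eq:sigma}. For the second, we expand the square and divide the pairs $(x,y)$ into three ranges.

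\emph{Pairs with $\Gamma(x,y) \le Q^{1/2}$.} Again by Lemma \ref{lem:pairs}(3), these contribute the integral against $\nu_P\otimes\nu_P$ of
\[
I(\Phi^2;x,y)\prod_{p \notin \Sigma}d_p(x_L,y_L)^{-1}+o(\Gamma(x_L,y_L)).
\]
The main term is $O(\Gamma(x,y))$ by Lemma \ref{lem:point}(5). By Theorem \ref{thm:spacing}, the error term integrates to $o(1)$, and the pairs with $\Gamma(x,y) > M$ contribute $O(M^{-\eta})$. On the other pairs, the main term is $O(M)$, and $d_p = 1$ unless $p = O(M)$. So we may truncate it to a bounded function of finitely many places, which is continuous almost everywhere for $\nu\otimes\nu$. Let $P \to \infty$ and then $M \to \infty$. By \eqref{eq:tail} and \eqref{eq:sigma}, the upper limit is at most $\mathfrak{S}_\Sigma\int\Phi^2\sigma^2$.

In the other two ranges we need only upper bounds, for which we use the following remark. Given fixed integral linear maps $\iota_j$ into $V_\ZZ$, the uniform law on a ball of radius $O(N)$ is at most a constant times the law of
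\begin{equation} \label{eq:dominate}
F = F_*+\sum_j\iota_jF_j'.
\end{equation}
Here the $F_j'$ are uniform in balls of radius $N$, the vector $F_*$ is uniform in a sufficiently large ball of radius $O(N)$, and all are independent and integral.

\emph{Pairs with $Q^{1/2} < \Gamma(x,y) < \infty$.} Use \eqref{eq:dominate} with the map $\iota$ of \eqref{eq:iota}. Given $F_*$, vanishing at $x$ and $y$ prescribes $F'(u_x)$ and $F'(u_y)$. By Lemma \ref{lem:pairs}(2), this has probability $\ll \Gamma(x,y)/(N^2|u_x||u_y|)$. So the integrand is at most $R^C\Gamma(x,y)$. By Theorem \ref{thm:spacing}, the contribution is $O(R^CQ^{-\eta/2}) = o(1)$.

\emph{Pairs with the same image in $\bar G$.} The image determines $x_E$, up to sign, for all visible $E$. Divide each fiber into classes by fixing these $x_E$, the $x_E$ with $\beta(E) = 0$, and the integers $c$ of Lemma \ref{lem:point}(4). There are at most $R^C$ classes in a fiber. By the Cauchy--Schwarz inequality, at the cost of a factor $R^C$ we may consider only pairs in the same class.

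Let $z_1(x),\dots,z_n(x)$ be all the entries of the $x_{E_{s,1}}$ for the hidden blocks $s$. Write $\delta_j = \delta_s$ if $z_j$ comes from the block $s$, so that $|z_j| \le Z_j := Q^{\delta_j}R^C$. By Lemma \ref{lem:hidden}(1) and \eqref{eq:small},
\begin{equation} \label{eq:theta}
Q^{\delta_1+\dots+\delta_n} \le \Theta \qquad\text{and}\qquad Q^{2\delta_j} \le \Theta .
\end{equation}
For a hidden block with $n_s \ge 2$, the matrix $x_{E_{s,1}}$ determines the image of $x$ in the corresponding adjoint factor, and hence the other $x_{E_{s,a}}$ up to sign. Thus, by Lemma \ref{lem:hidden}(1), the class and the $z_j$ determine all $x_E$ up to sign. These determine the image of $x$ in $G^{\mathrm{ad}}\times G^{\mathrm{ab}}$, and so $x$ up to $O(1)$ choices.

Put $z_0 = 1$ and $\delta_0 = 0$. Lemma \ref{lem:point}(4), applied to \eqref{eq:L} and \eqref{eq:Ls}, provides maps $\iota_0,\dots,\iota_n$ with
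\[
(\iota_jF')(x_L) = c_jz_j(x)F'(u_j).
\]
Here the integer $c_j \ne 0$ and the primitive tensor $u_j$ depend only on the class, and $L_j := N|u_j| \gg \Theta Q^{-\delta_j}$. By Lemma \ref{lem:pairs}(1), the integer $f_j = F_j'(u_j) \in [-L_j,L_j]$ takes each value with probability $O(1/L_j)$.

Fix $x$, put $\Delta_j = z_j(x)-z_j(y)$, and take $F$ as in \eqref{eq:dominate}. Given $F_*$, the equation $F(x_L) = F(y_L)$ prescribes $\sum_{j \ge 1}c_j\Delta_jf_j$. After that, $F(x_L) = 0$ prescribes $f_0$, which costs a factor $O(1/\Theta)$. Subtracting one solution from the others reduces the first equation to a homogeneous one. Summing over $y$ in the class, we obtain
\[
\sum_y\Pr[F(x_L) = F(y_L) = 0] \ll \frac{\#\{(\Delta,f) : |\Delta_j| \le 2Z_j,\ |f_j| \le 2L_j,\ \sum_{j \ge 1}c_j\Delta_jf_j = 0\}}{\Theta L_1\cdots L_n}.
\]
If $\Delta_jf_j \ne 0$ for some $j$, the other variables determine $(\Delta_j,f_j)$ up to $Q^{o(1)}$ choices, by the divisor bound. After division by $L_1\cdots L_n$, such solutions contribute $Q^{o(1)}L_j^{-1}\prod_{i \ne j}Z_i$. The solutions with all $\Delta_jf_j = 0$ contribute $O(\prod_j(1+Z_j/L_j))$. Both are at most $R^C$ by \eqref{eq:theta}, so the sum over $y$ is at most $R^C/\Theta$.

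Finally, $N|x_L| \le \Theta R^C$, and $\nu_P(\{y\}) \le Q^{-\beta(-K_X)}P^{o(1)}$ by Lemma \ref{lem:point}(2). So this range, which includes the diagonal, contributes at most
\[
R^C\,\Theta\,Q^{-\beta(-K_X)} = R^CQ^{-1/10} = o(1). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Let $\Ocal' \subset \Ocal$ be open and bounded, and let $\Phi$ be supported in $\Ocal'$. Let $\mathbf{1}_{\mathrm{sol}}$ be the indicator function of the $F \in V_\ZZ$ with $S_F(\QQ) \ne \emptyset$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:moments},
\[
\liminf\EE[\mathbf{1}_{\Ocal'}\mathbf{1}_{\mathrm{sol}}] \ge \frac{(\int\Phi\sigma)^2}{\mathfrak{S}_\Sigma\int\Phi^2\sigma^2}.
\]
Since $\sigma > 0$ almost everywhere on $\Ocal'$, the functions $\Phi\sigma$ are dense in $L^2(\Ocal')$. Therefore
\begin{equation} \label{eq:lower}
\liminf\EE[\mathbf{1}_{\Ocal'}\mathbf{1}_{\mathrm{sol}}] \ge \mathfrak{S}_\Sigma^{-1}\vol\Ocal' .
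\end{equation}

For $F_v$ outside a set of measure zero, $S_{F_v}$ is smooth and geometrically irreducible, meets $G$, and is not stable under the left action of $H$. If it has a $\QQ_v$-point, such points are Zariski dense in it. So it has a point $g_v \in G(\QQ_v)$ at which it is transversal to the $H$-orbit. By Lemma \ref{lem:point}(1), almost every $F \in V_\Sigma$ that is soluble at all places of $\Sigma$ thus lies in the set $\Ocal$ attached to some choice of data in Construction \ref{cons}.

Consider the soluble $F \in V_\Sigma$ whose real component lies in the open unit ball. Up to an arbitrarily small measure, they are covered by finitely many disjoint open sets $\Ocal'$, each lying over this ball and inside some $\Ocal$. The constant $\mathfrak{S}_\Sigma$ does not depend on the data. So by \eqref{eq:lower}, the $F \in V_\ZZ$ with $S_F(\QQ) \ne \emptyset$ have lower density at least
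\[
\mathfrak{S}_\Sigma^{-1}\prod_{v \in \Sigma}c_v .
\]
This is positive, because a general member of $|L|$ through $1 \in G$ is smooth there, so each $c_v > 0$. On the other hand, local solubility is a closed condition. Hence the everywhere locally soluble $F$ have upper density at most $\prod_{v \in \Sigma}c_v$. As $\Sigma$ grows, $\mathfrak{S}_\Sigma \to 1$. Both densities therefore exist, are positive, and equal $\prod_v c_v$.
\end{proof}

\end{document}
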